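\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\E{\mathbb E}\def\1{\mathbf 1}\def\ep{\varepsilon}
\def\la{\lambda}\def\cS{\mathcal S}\def\cR{\mathcal R}\def\cC{\mathcal C}
\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cD{\mathcal D}\def\cW{\mathcal W}
\def\cK{\mathcal K}\def\sF{\mathsf F}\def\sS{\mathsf S}\def\Q{\mathbf Q}
\def\dm{\mathsf d}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Ent}{Ent}
\title{2D Coulomb Gases with Fractal Equilibrium Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We expand the free energy of the two-dimensional Coulomb gas up to $o(n)$, at
every inverse temperature $\beta\in(0,\infty]$, for equilibrium measures that
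need neither have a density nor be carried by curves. The main assumption is
that the equilibrium measure is uniformly perfect. We prove that the term of
order $n$ is determined by the statistics of the blow-ups of this measure and of
the effective potential at the scale of one particle.

For self-similar measures and hyperbolic Julia sets, the coefficient of $n\log n$
is given by the dimension, and the coefficient of $n$ is a constant or a periodic
function of $\log n$. Examples show that this function can be nonconstant, and
that the local formula is false without uniform perfectness. We also bound the
Fekete discriminant of every continuum of capacity one by $C^nn^n$.
\end{abstract}

\noindent{\bf keywords:} Coulomb gas, partition function, Fekete sets, uniformly
perfect measure, self-similar measure, Julia set.

\section{Introduction}

The subject of this paper is the behavior for large $n$ of
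\[
Z_n^\beta=\int_{(\R^2)^n}e^{-\frac\beta2w_n}\,dx_1\dots dx_n,\qquad
w_n=-\sum_{i\ne j}\log|x_i-x_j|+n\sum_{i=1}^nV(x_i),
\]
and of $\min w_n$, the energy of weighted Fekete sets. To treat both at once we
put $\tau=2/\beta$ and
\[
\sF_n=-\tau\log(Z_n^\beta/n!)\quad(\beta<\infty),\qquad
\sF_n=\min w_n\quad(\beta=\infty).
\]
To leading order $\sF_n$ is $n^2I(\mu)$, where the equilibrium measure $\mu$
minimizes $I(\mu)=-\iint\log|x-y|\,d\mu\,d\mu+\int V\,d\mu$ among probability
measures.

Sandier and Serfaty \cite{SS} assumed that $V$ is $C^3$, that $\Delta V$ lies
between positive constants, and that the support of $\mu$ has a $C^1$ boundary.
They identified the term of order $n$ in $\min w_n$. For $\log Z_n^\beta$ they gave
upper and lower bounds at that order, which match as $\beta\to\infty$. Lebl\'e and
Serfaty \cite{LS} then proved that this term exists for every $\beta$ when $\mu$
has a H\"older density on a regular support. Rates of convergence were obtained in
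\cite{BBNY,AS,Se}. For $\beta=2$ longer expansions are available, see \cite{Det}
for general regular potentials and \cite{AFLS} for radial hard walls. Gases on a
smooth Jordan curve are treated in \cite{CJ,JW}. For the leading order with
general walls we refer to \cite{Ch}.

In all these expansions $\mu$ looks, under magnification, like Lebesgue measure on
a plane or on a line. This is not the case for a gas in a container with fractal
boundary, for the Fekete points of a Julia set, or for many H\"older continuous
potentials. Our main result covers these situations together with the one of
\cite{SS}. It involves the radius $r_n(x)$ at which a disc centered at $x$ has
$\mu$-measure about $1/n$, and the law $\Q_n$ of the environment seen at that
scale from a $\mu$-random point. Both are defined in Section \ref{s:env}.

\begin{theo}\label{th1}
Let $\beta\in(0,\infty]$. Assume \eqref{growth}, \eqref{U} and, if
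$\beta<\infty$, \eqref{T} below. Define $f_n$ by
\begin{equation}\label{main}
\sF_n=n^2I(\mu)+(1-2\tau)\,n\int\log r_n\,d\mu+nf_n .
\end{equation}
Then $f_n$ is bounded. For every $\ep>0$ there is a bounded continuous function
$g_\ep$ on the environments of large enough total mass, depending only on
$\ep,\beta$ and the constants in \eqref{U} and \eqref{T}, such that
\begin{equation}\label{local}
\limsup_{n\to\infty}\Big|f_n-\int g_\ep\,d\Q_n\Big|\le\ep .
\end{equation}
In particular, along any subsequence on which $\Q_n$ converges to some $\Q$, $f_n$
converges to a limit that depends only on $\beta$ and $\Q$.
\end{theo}

The function $g_\ep$ is an explicit average of free energies of boundedly many
particles in a disc, see \eqref{defg}. In the setting of \cite{SS}, $\Q_n$
converges to a Dirac mass at the flat environment, and $r_n$ is equivalent to a
constant times $(n\,d\mu/dx)^{-1/2}$. Theorem \ref{th1} then gives back the
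expansion of \cite{LS}.

\subsection{Assumptions and the splitting of the Hamiltonian}

The potential $V:\R^2\to(-\infty,\infty]$ is lower semicontinuous and finite on a
nonpolar set. We keep the growth conditions of \cite{SS}: for some $\beta_1>0$,
\begin{equation}\label{growth}
\lim_{|x|\to\infty}\big(\tfrac12V-\log|x|\big)=\infty,\qquad
\int_{|x|>1}e^{-\beta_1(V/2-\log|x|)}dx<\infty .
\end{equation}
By \cite[Theorem I.1.3]{ST}, $\mu$ is unique and has compact support $\Sigma$.
Moreover, with $U^\mu=-\log|\cdot|*\mu$ and a suitable constant, the function
$\zeta=U^\mu+V/2-\mathrm{const}$ vanishes $\mu$-a.e.\ and is nonnegative outside a
polar set. We take $\zeta\ge0$ everywhere. This is automatic if $V$ is continuous,
and in general it amounts to raising $V$ on a polar set.

The regularity assumptions of \cite{SS} are replaced by \emph{uniform
perfectness}: there are $A\ge1$ and $\alpha\in(0,1]$ such that
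\begin{equation}\label{U}
\mu(B(x,t))\le A\,(t/t')^\alpha\mu(B(x,t'))\quad\text{whenever $t\le t'$ and
$B(x,t')\not\supset\Sigma$.}
\end{equation}
Discs are open. We do not assume that $\mu$ is doubling. By \eqref{U}, $U^\mu$ is
continuous, so $\zeta$ is lower semicontinuous. When $\beta<\infty$ the particles
also need some room near $\Sigma$: we ask that for some $\kappa\ge1$
\begin{equation}\label{T}
\big|\{y\in B(x,t):\zeta(y)\le\kappa\,\mu(B(x,t))\}\big|\ge t^2/\kappa
\qquad(x\in\Sigma,\ t\le\operatorname{diam}\Sigma).
\end{equation}
Both conditions hold under the hypotheses of \cite{SS}, since there $\zeta=0$ on
$\Sigma$ and $\mu(B(x,t))\asymp|\Sigma\cap B(x,t)|\asymp t^2$.

For a configuration $X$ with counting measure $\nu$, and a measure $\la'$ of the
same mass, let
\[
F(X,\la')=-\iint_{x\ne y}\log|x-y|\,d(\nu-\la')(x)\,d(\nu-\la')(y).
\]
Expanding this product gives the splitting formula of \cite{SS}:
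\begin{equation}\label{split}
w_n=n^2I(\mu)+F(X,\la)+2\int\xi\,d\nu,\qquad\la=n\mu,\quad\xi=n\zeta .
\end{equation}

\subsection{The local environment}\label{s:env}

For $0<2L<\la(\R^2)$ we set
\[
R_L(x)=\int_1^2\sup\{t:\la(B(x,t))\le uL\}\,du,\qquad r_n=R_1 .
\]
The function $R_L$ is $1$-Lipschitz. Thanks to the average in $u$, it depends
continuously on $\la$ for vague convergence. The \emph{environment} at
$x\in\Sigma$ is the pair
\[
E\mapsto\la(x+r_n(x)E),\qquad z\mapsto\xi(x+r_n(x)z),
\]
and $\Q_n$ is its law when $x$ has law $\mu$. In general an environment is a
measure satisfying \eqref{U}, together with a lower semicontinuous function
$\xi\ge0$. On the first component we use vague convergence. On the second we use
$\Gamma$-convergence if $\beta=\infty$. If $\beta<\infty$ we replace $\xi$ by
$e^{-\beta\xi}dx$, an element of the vaguely compact set of measures bounded by
Lebesgue measure. Thus $\Q_n$ is a tangent measure distribution, except that the
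scale is fixed by the mass rather than by the length.

\subsection{Further results}

We apply Theorem \ref{th1} to two families of examples.
\begin{itemize}
\item[(a)] $\mu=\sum_ip_i(\phi_i)_\#\mu$ is a self-similar measure. The $\phi_i$
are at least two similarities with ratios $c_i<1$, the sets $\phi_i(\Sigma)$ are
disjoint, $p_i>0$, and $\zeta=0$ near $\Sigma$. For instance
$V=-2U^\mu+\dist(\cdot,B)^2$, with $B$ a large disc. We put
$\dm=\sum p_i\log p_i/\sum p_i\log c_i$.
\item[(b)] $f$ is a hyperbolic polynomial of degree $d\ge2$, and $V$ is $0$ on its
filled Julia set and $+\infty$ elsewhere. If $\beta<\infty$ we suppose that $f$ has
a finite attracting cycle. We put $\dm=\log d/\int\log|f'|\,d\mu$.
\end{itemize}

\begin{theo}\label{th2}
In cases {\rm(a)} and {\rm(b)}, for every $\beta\in(0,\infty]$, there is a
continuous function $\varphi_\beta$ such that
\[
\sF_n=n^2I(\mu)+\frac{2\tau-1}{\dm}\,n\log n+n\,\varphi_\beta(\log n)+o(n).
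\]
In case {\rm(b)}, $\varphi_\beta$ has period $\log d$. In case {\rm(a)}, it has
period $h$ if the numbers $\log p_i$ generate the group $h\mathbb Z$, and it is
constant if they generate a dense group.
\end{theo}

For finite $\beta$, the coefficient of $n\log n$ in $\log Z_n^\beta$ is therefore
$1+(\beta/2-2)/\dm$, in place of the value $\beta/4$ of \cite{SS}. One might hope
that $\varphi_\beta$ is always constant, or that Theorem \ref{th1} holds for every
$V$. Both statements are false.

\begin{theo}\label{th3}
{\rm(i)} There is an example of type {\rm(a)} for which $\varphi_\beta$ is
nonconstant for all large $\beta$, including $\beta=\infty$.

{\rm(ii)} Let $\beta=\infty$. There is a continuous $V$ satisfying \eqref{growth},
and a subsequence along which $f_n\to\infty$, while $\Q_n$ converges to a
subsequential limit of the laws of an example of type {\rm(a)}.
\end{theo}

Our last result concerns $\Delta_n(\cK)=\max_{x_i\in\cK}\prod_{i\ne j}|x_i-x_j|$.
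For a continuum of capacity one, Pommerenke \cite{Po} proved that
$n^n\le\Delta_n\le(4e^{-1}\log n+4)^nn^n$. We remove the logarithm.

\begin{theo}\label{th4}
There is an absolute constant $C$ such that $\Delta_n(\cK)\le C^nn^n$ for every
continuum $\cK$ of logarithmic capacity one and every $n\ge2$.
\end{theo}

The screening procedure of \cite{SS,LS} and the stationary processes of \cite{LS}
rely on a flat background, and we use neither. We write the energy as an integral
over discs, following Fefferman and de la Llave \cite{FL}. We then cut the gas
along a random packing by discs. Packings by balls go back to Lieb and Lebowitz
\cite{LL}, averaging over the cuts is in the spirit of Graf and Schenker
\cite{GS}, and Neumann energies are used for gluing as in \cite{SS,AS}. The new
point is Lemma \ref{lens}. By scale invariance, the cost of a circular cut,
\emph{integrated over all circles}, is bounded by the energy itself. So a sparse
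random family of cuts, spread over many scales, costs almost nothing. The renewal
argument for Theorem \ref{th2} follows Lalley's work on packing numbers \cite{La};
see also \cite{RV} for short-range Riesz energies.

Several questions remain. We obtain no rate in \eqref{local}, and we do not improve
the known remainders for smooth potentials. We do not know the weakest averaged
form of \eqref{U} that suffices, nor whether $\varphi_\beta$ oscillates for some
connected Julia set.

Section \ref{s2} contains the disc formula and Section \ref{s3} the a priori
bounds. In Section \ref{s4} we define the free energy of a cell and state the
construction, whose proof is deferred to Section \ref{s7}. Theorem \ref{th1} is
proved in Section \ref{s5}, and the other theorems in Section \ref{s6}.

\section{The energy as an integral over discs}\label{s2}

All terms of \eqref{main} transform consistently under similarities, so we assume
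$0\in\Sigma$ and $\operatorname{diam}\Sigma=1$. For $x\in\Sigma$, \eqref{U} then
extends to $t'\le4$ with a larger constant. Constants $C$ depend only on
$\beta,A,\alpha,\kappa$, and subscripts indicate further dependence.

On the set of discs $B=B(a,t)$ we use the measure
\[
dB=\frac{da\,dt}{\pi t^3},
\]
and $|\mathcal A|$ is the measure of a family $\mathcal A$ of discs. The discs that
contain a given point have their radius distributed as $dt/t$. We write $kB$ for
$B(a,kt)$, $\langle f,f'\rangle=-\iint\log|x-y|\,df\,df'$, and
$\|f\|^2=\langle f,f\rangle$.

\begin{lem}\label{disc}
Let $X$ consist of $k$ distinct points, let $\la'$ be a compactly supported measure
of mass $k$ with bounded potential on compact sets, and let $q=\nu-\la'$. For every
$T>0$,
\begin{equation}\label{FL}
F(X,\la')=\int\big(q(B)^2-\nu(B)\1_{t<T}\big)\,dB+k\log T-\frac k2 .
\end{equation}
Also $\langle f,f'\rangle=\int f(B)f'(B)\,dB$ for compactly supported signed
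measures of total mass zero, if $\langle|f|,|f'|\rangle<\infty$.
\end{lem}

\begin{proof}
Let $\pi\gamma(u)$ be the area common to two unit discs with centers at distance
$u$. As $T'\to\infty$,
\[
\int_{t<T'}\1_B(x)\1_B(y)\,dB=\int_0^{T'}\gamma\Big(\frac{|x-y|}t\Big)\frac{dt}t
=\log\frac{T'}{|x-y|}-\frac12+o(1).
\]
Integrate this against $q\otimes q$ off the diagonal, where that measure has total
mass $-k$. The second formula is obtained in the same way.
\end{proof}

By definition, $\la(B(x,R_L(x)))\le2L$, and $\la(B(x,t))>L$ for $t>R_L(x)$. Hence
\eqref{U} gives, for $L\ge1$,
\begin{equation}\label{frost}
\la(B(x,t))\le2AL\,(t/R_L(x))^\alpha\quad(t\le R_L(x)),\qquad
R_L\le CL^{1/\alpha}R_1 .
\end{equation}

\begin{lem}\label{vol}
We have $|\{B:t\le1,\ \la(B)>L\}|\le Cn/L$ for $L>0$. For $2L<n$ and $T\ge1$ we
have $\int_{\{R_L<T\}}R_L^{-2}\,dx\le C_T\,n/L$.
\end{lem}

\begin{proof}
Call $v(L)$ the first quantity. It vanishes for $L\ge n$. If
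$\la(3B)\le18\la(B)$, then $1\le18\int_B\la(B(y,2t))^{-1}d\la(y)$. Such discs thus
contribute at most
\[
18\int d\la(y)\int_0^1\frac{\1\{\la(B(y,2t))>L\}}{\la(B(y,2t))}\frac{dt}t\le\frac{Cn}L,
\]
by \eqref{U}. The other discs contribute at most $9v(18L)+C$. So
$v(L)\le Cn/L+9v(18L)$, and we iterate. For the second bound, use the discs with
$R_L(a)<t<2R_L(a)$ where $R_L\le1/2$, and the inequality $R_L(a)\ge|a|-1$
elsewhere.
\end{proof}

\section{First bounds on the free energy}\label{s3}

Let $\beta<\infty$ and $\omega=e^{-\beta\xi}dx$. The mass of $\omega$ stays bounded
as $n\to\infty$, by \eqref{growth}. For the law $P$ of a finite configuration, let
$H(P)$ be the expected logarithm of its density with respect to
$\sum_k\omega^{\otimes k}/k!$. We put
\[
\sS(P)=\tau H(P)\quad(\beta<\infty),\qquad
\sS(P)=2\,\E\!\int\xi\,d\nu\quad(\beta=\infty).
\]
By \eqref{split} and the Gibbs variational principle,
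\begin{equation}\label{gibbs}
\sF_n=n^2I(\mu)+\min_P\big\{\E F(X,\la)+\sS(P)\big\},
\end{equation}
the minimum being over laws of $n$ points.

We use two standard facts. First, if $\Pi_\omega$ is the Poisson process of
intensity $\omega$, then
$H(P)=\Ent(P|\Pi_\omega)-\omega(\R^2)$; relative entropy with respect to a Poisson
process is nonnegative, and superadditive over disjoint regions. Second, if $X$ is
split at random into $X'\sqcup X''$, then
\begin{equation}\label{entsplit}
H(X)=H(X',X'')+\text{(Shannon entropy of the splitting given $X$)}.
\end{equation}
Here $H(X',X'')\ge H(X')+H(X'')$, with equality under independence.

Let $r=\min(10,R_1)$, which equals $r_n$ on $\Sigma$. A disc $B(a,t)$ is
\emph{small} if $t<r(a)/10$. We call $\cS$ the family of small discs and $\cR$ the
family of the other discs with $t<1$. A disc containing $x$ is small if
$t<r(x)/11$, and is not small if $t\ge r(x)/9$. Therefore
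\[
s(x):=\int_\cR\1_B(x)\,dB=-\log r(x)+O(1).
\]
Let $\sigma_0=r^{-2}\1_{r<10}\,dx$. Lemma \ref{vol} and \eqref{frost} give
\begin{equation}\label{basic}
\sigma_0(\R^2)\le Cn,\qquad|\cR\cap\{a\in E\}|\le C\sigma_0(E),\qquad
\sup_x\int_\cS\1_B(x)\la(B)\,dB\le C .
\end{equation}
For $\beta<\infty$ we also set $\sigma=e^{2s}\omega\le C(\sigma_0+\omega)$.

Write $q=\nu-\la$, $N=\nu(B)$, $M=\la(B)$ and
\[
\Psi(B)=q(B)^2-N\1_\cS+(2\tau-1)\,q(B)\1_\cR,\qquad
\tilde\sS(P)=\sS(P)-2\tau\,\E\!\int s\,d\nu .
\]
For $\beta<\infty$ we have $\tilde\sS(P)=\tau(\Ent(P|\Pi_\sigma)-\sigma(\R^2))$.
Since $\int s\,dq=\int_\cR q(B)\,dB$, formula \eqref{FL} yields
\begin{equation}\label{Phi}
\Phi(P):=\E F(X,\la)+\sS(P)-(2\tau-1)\int s\,d\la
=\E\int\Psi\,dB+\tilde\sS(P)-\frac n2 .
\end{equation}
We put $G=\min\Phi$, so that
\begin{equation}\label{fG}
nf_n=G+(2\tau-1)\int(s+\log r)\,d\la .
\end{equation}

On $\cS$ we have $M\le2$ and $\Psi=N(N-1)-2NM+M^2=q^2-q-M$. Thus
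\begin{equation}\label{point}
\Psi\ge-2NM\ \text{ on }\cS,\qquad\Psi\ge-C\ \text{ if }t<1,\qquad
\Psi\ge0\ \text{ if }t\ge1 .
\end{equation}
Define $\cE(X)=\int_{B\notin\cS}q(B)^2dB+\int_\cS N(N-1)\,dB$. On $\cR$ we have
$\Psi\ge q^2/2-C$. So \eqref{basic} gives, for large $n$,
\begin{equation}\label{apriori}
\Phi(P)\ge\tfrac12\E\cE-Cn,\qquad F(X,\la)+\int s\,d\nu\le\cE+Cn .
\end{equation}
When $\beta=\infty$ these bounds hold for all $n\ge3$, with $C$ depending only on
$A$ and $\alpha$.

For a disc $D$, let $\cC(D)$ be the family of discs whose boundary meets
$\partial D$. We set
\[
\cB_D(q)=\int_{\cC(D)}q(B\cap D)^2\,dB,\qquad
b_D(x)=\int_{\cC(D)}\1_B(x)\,dB\quad(x\in D).
\]
If $D$ has radius $\ell$, then $0\le b_D\le C+\log(\ell/\dist(\cdot,\partial D))$.

\begin{lem}[Total cost of all cuts]\label{lens}
For every configuration of $n$ distinct points,
\[
\int_{D\notin\cS}\cB_D(q)\,dD\le C(\cE+n).
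\]
\end{lem}

\begin{proof}
The measure $dB\,dD$ on crossing pairs is invariant under similarities. Hence
\[
\int_{\ell<T}\int_{\cC(D)}\1_{B\cap D}(x)\1_{B\cap D}(y)\,dB\,dD
=\int_0^T\gamma_1\Big(\frac{|x-y|}\ell\Big)\frac{d\ell}\ell,
\]
where $\gamma_1$ vanishes beyond $2$ and $c_1:=\gamma_1(0)$ is the average of $b_D$
over $D$.

We claim that $0\le c_1-\gamma_1(u)\le Cu\log(1/u)$ for small $u=|x-y|$. Take
$\ell=1$. The pairs for which $\partial D$ separates $x$ from $y$ contribute at most
$C\int_0^u\log(1/v)\,dv$. Those for which $\partial B$ does contribute at most
$C\int\min(1,u/t)\min(t,1/t)\,dt/t$. This proves the claim.

The kernel above is therefore $c_1\log(T/|x-y|)+c_2+o(1)$ as $T\to\infty$. The proof
of Lemma \ref{disc} now gives
\[
\iint_{B\in\cC(D)}\big(q(B\cap D)^2-\nu(B\cap D)\1_{\ell<1}\big)\,dB\,dD
=c_1F(X,\la)-c_2n .
\]
For $D\in\cS$ the integrand is at least $-2\nu(B\cap D)\la(D)$, whose integral is at
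least $-Cn$ by \eqref{frost}. The integral of $\nu(B\cap D)$ over $D\in\cR$ is at
most $c_1\int s\,d\nu+Cn$. We conclude with \eqref{apriori}.
\end{proof}

\section{Cell energies and a construction}\label{s4}

Let $D=B(a,\ell)$, let $X\subset D$, and let $\la'$ be a measure on $D$ of the same
mass. Denote by $\hat q$ the balayage of $q=\nu-\la'$ onto $\partial D$. The Neumann
energy in $D$ is
\[
F_D(X,\la')=F(X,\la')+\|\hat q\|^2,\qquad
\|\hat q\|^2=\sum_{j\ge1}\frac1j\Big|\int\Big(\frac{z-a}\ell\Big)^jdq(z)\Big|^2 .
\]

\begin{lem}\label{neu}
We have $\|\hat q\|^2\le\cB_D(q)$. For neutral pairs $(X_D,\la_D)$ in disjoint discs,
$F(\bigcup X_D,\sum\la_D)\le\sum F_D(X_D,\la_D)$.
\end{lem}

\begin{proof}
We have $\|\hat q\|^2=\langle q,\hat q\rangle=\int q(B)\hat q(B)\,dB$, and only
crossing discs contribute. The first claim follows from the Cauchy--Schwarz
inequality.

The interaction of two cells equals that of their balayages. So it suffices to show
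that $\|\sum\hat q_D\|^2\le2\sum\|\hat q_D\|^2$. The potential $u_D$ of $\hat q_D$ is
symmetric under inversion in $\partial D$. Hence
$\int_D|\nabla u_D|^2=\pi\|\hat q_D\|^2$, and
$\int\phi\,d\hat q_D=\pi^{-1}\int_D\nabla u_D\cdot\nabla\phi$ for every $\phi$ of
finite Dirichlet integral. Take $\phi=\sum u_D$, for which
$\int|\nabla\phi|^2=2\pi\|\sum\hat q_D\|^2$, sum over $D$, and apply the
Cauchy--Schwarz inequality.
\end{proof}

For $\la(D)>0$ let $\varpi_D=\la|_D/\la(D)$. For an integer $k\ge0$ let
\[
G_k(D)=\inf_P\big\{\E F_D(X,k\varpi_D)+\sS(P)\big\}-(2\tau-1)\,k\int s\,d\varpi_D,
\]
where $P$ is a law of $k$ points in $D$. In particular $G_0=0$. This quantity is
invariant under dilations, provided a dilation by $1/\ell$ replaces $s$ by
$s+\log\ell$.

\begin{pro}\label{glue}
For every $\ep>0$ there is $p$ such that the following holds for large $n$. For any
finite family of disjoint discs and any integers $0\le k_D\le\la(D)$,
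\[
G\le\sum_DG_{k_D}(D)+p\Big(n-\sum_Dk_D\Big)+\ep n .
\]
\end{pro}

Applied to the empty family, this gives $G\le Cn$. By \eqref{apriori} and
\eqref{fG}, $f_n$ is bounded, and a minimizer of $\Phi$ satisfies $\E\cE\le Cn$.

From now on $\ep$ and $p$ are fixed. The free energy of the cell $D$ is
\begin{equation}\label{GD}
G(D)=\min_{0\le k<\la(D)}\Big\{G_k(D)+p\,(\la(D)-k)+\frac1{\la(D)-k}\Big\}.
\end{equation}
The last term only serves to make $G(D)$ continuous in $\la$.

\section{Lower bound via a random packing and conclusion}\label{s5}

\subsection{The packing}

We use parameters $m,K,\Lambda\ge2$ and $c\in(0,1)$, and we put $\eta=e^{-m/c}$ and
$R=R_\Lambda$. A quantity is \emph{negligible} if, after division by $n$, it tends to
$0$ when we let successively
\[
n\to\infty,\quad\Lambda\to\infty,\quad c\to0,\quad K\to\infty,\quad m\to\infty .
\]
Let $P$ minimize $\Phi$, and let $\rho$ be its intensity measure.

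Independently of $X$, draw a Poisson family of discs with intensity $c\,dD$ on
\[
\cW=\{B(a,\ell):\eta R(a)\le\ell\le R(a)/10,\ R(a)<1\}.
\]
Call a Poisson disc \emph{free} if it meets no larger Poisson disc. Free discs are
disjoint. Keep each free disc with probability $\chi(D)$, a continuous function of
$(\la(D),\la(2D))$. We require that $\chi=0$ unless
\begin{equation}\label{good}
\la(D)\ge3,\qquad\la(2D)\le K\la(D),
\end{equation}
and that $\chi=1$ if $\la(D)\ge4$ and $\la(2D)\le K\la(D)/2$. The discs kept are the
\emph{cells}, and $\cD$ is their family. Cells are not small.

By Lemma \ref{vol}, $|\cW|\le C_\eta n/\Lambda$. On small discs
$q^2\le2N(N-1)+5$, so $\int_\cW q(D)^2dD\le2\cE+5|\cW|$. The Cauchy--Schwarz
inequality then gives
\begin{equation}\label{few}
\E\sum_{D\text{ Poisson}}\big(1+|q(D)|\big)\le C_\eta\,n/\sqrt\Lambda .
\end{equation}

\begin{lem}\label{cover}
Let $O$ be the set of $x$ with $R(x)\le1/2$ such that $B(x,\eta^2R(x))$ lies in no
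cell. Then $\E(\la+\rho+\sigma_0)(O)$ is negligible.
\end{lem}

\begin{proof}
Fix $x$ with $R(x)\le1/2$. The number of Poisson discs containing $x$ has mean
$m+O(1)$. The largest of them is free and contains $B(x,\eta^2R(x))$, unless one of
three events occurs.
\begin{itemize}
\item[-] No Poisson disc contains $x$. This has probability at most $Ce^{-m}$.
\item[-] A Poisson circle meets $B(x,\eta^2R(x))$. This has probability at most
$C\eta$.
\item[-] A Poisson disc containing $x$ is crossed by a larger one. The larger discs
crossing a given disc have bounded measure, so this has probability at most $Ccm$.
\end{itemize}
Our three measures have mass $O(n)$, so these events contribute a negligible amount.

It remains to consider the free discs that are discarded. Their expected $\la$-mass
is at most
\[
4c|\cW|+\frac{2c}K\int_\cW\la(2D)\,dD\le\frac{C_\eta n}\Lambda+\frac{Cmn}K,
\]
which is negligible. By \eqref{few}, so is their $\rho$-mass.

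For $\sigma_0$, fix $L\ge1$. By Lemma \ref{vol}, the points with $R_L<4r$ have
$\sigma_0$-mass at most $Cn/L$, and those with $\eta^2R<2r$ have negligible mass. For
any other $x$ under consideration, $B(x,2r(x))$ lies in a discarded disc and has
$\la$-mass more than $1$. Moreover $\la(B(x,4r(x)))\le2L$, so by \eqref{U} we have
$r(x)/C_L\le r(y)\le3r(x)$ for $y\in B(x,2r(x))$. Integrate the inequality
$r(x)^{-2}\le r(x)^{-2}\la(B(x,2r(x)))$ and use Fubini's theorem. The
$\sigma_0$-mass of these points is at most $C_L$ times the $\la$-mass of the
discarded discs. Since $L$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Cutting the gas into cells}

\begin{pro}\label{cut}
Up to a negligible error, $\E\sum_{D\in\cD}G(D)\le G$.
\end{pro}

\begin{proof}
\emph{Step 1: We drop what is not inside a cell.} For a cell $D$ let
\[
J_D=\E\int_{B\subset D}\Psi\,dB+\tilde\sS(P|_D)-\frac{\la(D)}2,
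\]
the expectation being over $X$. Consider in \eqref{Phi} the discs that lie in no
cell. Those with $\eta^2R(a)/4\le t<1$ have measure at most $C_\eta n/\Lambda$, and
$\Psi\ge-C$ on them. Those with $t<\eta^2R(a)/4$ are contained in
$O\cup\{R>1/2\}$. For large $n$ the set $\{R>1/2\}$ is at distance at least $1/4$
from $\Sigma$. Its $\sigma_0$-mass is then bounded, and small discs that meet it do
not meet $\Sigma$. By \eqref{basic}, \eqref{point} and superadditivity of entropy,
\begin{equation}\label{drop}
G\ge\sum_{D\in\cD}J_D-C(\la+\rho+\sigma_0)(O)-C_\eta n/\Lambda .
\end{equation}

\emph{Step 2: We rewrite $J_D$.} Dilate so that the cell $D$ has radius $1$, and
restrict all measures to $D$. Write $N_0=\nu(D)$, $M_0=\la(D)$, $q_0=N_0-M_0$, and
omit the index $D$ from $\varpi$, $b$ and $\cB$. By \eqref{U} and \eqref{good},
\begin{equation}\label{pi}
\varpi(B(x,t))\le AKt^\alpha\quad(x\in D,\ t\le1),\qquad\text{hence}\qquad
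\int_{B\not\supset D}\varpi(B)^2dB\le C_K .
\end{equation}
Also $M_0\le2\Lambda$, and $|s|\le C_\eta\log\Lambda$ on $D$ by \eqref{frost}.

The discs of radius less than $T$ that contain $D$ have measure
$\log T-3/2+o(1)$, and none of them is small. So on $D$
\[
s=\int_{B\subset D,\,B\notin\cS}\1_B\,dB+b_1-\frac32,\qquad
b_1:=\int_{\cC(D)\setminus\cS}\1_B\,dB\le b .
\]
Substituting in the definition of $J_D$ we find
\begin{multline}\label{J}
J_D=\E\Big[\int_{B\subset D}(q^2-N)\,dB-\int b_1\,d\nu+M_0+3\tau q_0
+(1-2\tau)\int b_1\,dq\Big]\\
+\sS(P|_D)-(2\tau-1)M_0\int s\,d\varpi .
\end{multline}
Here $|\int b_1\,dq|\le\cB(q)+|\cC(D)\setminus\cS|$. In the same way, \eqref{FL} and
Lemma \ref{neu} give, for $k$ points $X'$ with counting measure $\nu'$ and
$q'=\nu'-k\varpi$,
\begin{equation}\label{FD}
F_D(X',k\varpi)\le\int_{B\subset D}\big(q'(B)^2-\nu'(B)\big)dB+2\cB(q')-\int b\,d\nu'+k .
\end{equation}

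\emph{Step 3: We make the cell neutral.} Let $\tilde q=\nu-N_0\varpi=q-q_0\varpi$, and
let $\cE_D$ be the integral of $q(B)^2$ over the discs $B\subset D$ that are not
small. By \eqref{basic}, the small discs in $D$ satisfy
$\int|q(B)|\varpi(B)\,dB\le C(N_0+M_0)/M_0$. Together with \eqref{pi} this gives
\[
\int_{B\subset D}(\tilde q^2-q^2)\,dB\le C_K\big(1+q_0^2+|q_0|\cE_D^{1/2}\big),\qquad
\cB(\tilde q)\le2\cB(q)+C_Kq_0^2 .
\]

Put $k=\min(N_0,\lfloor M_0\rfloor-1)$ and $\theta=k/N_0$, with $\theta=1$ if
$N_0=0$. Then $M_0-k\ge1$, and both $M_0-k$ and $N_0-k$ are at most $|q_0|+2$. Let
$X'$ be a uniformly chosen subset of $k$ points of $X\cap D$. A given pair of points
is kept with probability at most $\theta^2$. So for every disc $B$,
\[
\E\big[q'(B)^2-\nu'(B)\,\big|\,X\big]\le\theta^2\big(\tilde q(B)^2-N\big).
\]
Since $\tilde q(B)^2-N\ge-N\min(1,2N_0\varpi(B))$, \eqref{pi} shows that
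\[
\int_{B\subset D}(\tilde q^2-N)\,dB\ge-C_KN_0\log(2+N_0).
\]
Inserting these two bounds in \eqref{FD}, we obtain
\begin{multline*}
\E\big[F_D(X',k\varpi)\,\big|\,X\big]\le\int_{B\subset D}(\tilde q^2-N)\,dB
-\int b\,d\nu+k+2\cB(\tilde q)\\
+3(1-\theta)\int b\,d\nu+C_K(N_0-k)\log(2+N_0).
\end{multline*}

If $\beta<\infty$, the deleted points have entropy $H\ge-\omega(D)\ge-\pi$. Hence
$H(X')\le H(P|_D)+\pi$ by \eqref{entsplit}. Conditioning on the value of $k$
increases $H$ on average by at most $\log(M_0+1)$. If $\beta=\infty$, deleting points
decreases $\sS$. We use the conditional laws of $X'$ as competitors in \eqref{GD},
average over $k$, and compare with \eqref{J}. The result is
\begin{multline}\label{err}
G(D)\le J_D+C|\cC(D)\setminus\cS|+\E\Big[C\cB(q)+C_K\big(q_0^2+|q_0|\cE_D^{1/2}\big)\\
+3(1-\theta)\int b\,d\nu+C_{\eta,K,p}(1+|q_0|)\log\Lambda\Big].
\end{multline}

\emph{Step 4: We sum the errors.} Cells occur with intensity at most $c\,dD$ and are
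not small. By Lemma \ref{lens},
\[
\E\sum_{D\in\cD}\big(\cB_D(q)+q(D)^2\big)\le Ccn .
\]
Since $\sum\cE_D\le\cE$, the first line in the bracket of \eqref{err} sums to at most
$C_K\sqrt c\,n$. The last term is negligible by \eqref{few}.

Next, $(1-\theta)\int b\,d\nu\le(N_0-k)^{1/2}(\int b^2d\nu)^{1/2}$ and
$\E\sum_D\int b_D^2\,d\nu\le Cmn$. So this term is negligible too, again by
\eqref{few}.

Finally, a disc with $t<\eta^2R(a)/4$ crosses on average at most $C\eta$ Poisson
discs. The remaining discs that cross a given cell have measure at most $C_\eta$.
Thus $\E\sum|\cC(D)\setminus\cS|\le C\eta|\cR|+C_\eta n/\Lambda$, which is
negligible. We conclude with \eqref{drop} and Lemma \ref{cover}.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

Apply Proposition \ref{glue} to $\cD$, with the integers that are optimal in
\eqref{GD}. It gives $G\le\sum_\cD G(D)+p\la(O)+\ep n$. By Lemma \ref{cover} and
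Proposition \ref{cut}, we can fix the parameters, depending only on
$\ep,\beta,A,\alpha,\kappa$, so that for large $n$
\[
\Big|G-\E\sum_{D\in\cD}G(D)\Big|\le2\ep n .
\]
The intensity of the cells with respect to $dD$ is
\[
w(D)=c\,\chi(D)\1_\cW(D)\exp\big(-c\,|\{D'\in\cW:\ D'\text{ is larger than }D
\text{ and meets }D\}|\big).
\]
By \eqref{fG}, $|f_n-\int g\,d\mu|\le2\ep$, where
\begin{equation}\label{defg}
g(x)=\int\1_D(x)\,w(D)\,\frac{G(D)}{\la(D)}\,dD
+(2\tau-1)\int_{t<r(x),\,B\notin\cS}\1_B(x)\,dB .
\end{equation}
As $n\to\infty$, $R$ tends to $0$ uniformly on $\Sigma$. So the truncations $R<1$ and
$r\le10$ play no role in \eqref{defg}. Hence $g(x)$ is a fixed function of the
environment at $x$, invariant under rotations and reflections.

This function is bounded. Indeed, the discs of $\cW$ that contain $x$ have bounded
measure, and $3\le\la(D)\le2\Lambda$ for a cell. Also $G(D)\le p\la(D)+1$, while
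$G(D)$ is bounded below by \eqref{FL} and \eqref{pi}.

It remains to prove continuity. Along a convergent sequence of environments, $r$ and
$R$ converge locally uniformly. Almost every circle has zero mass in the limit, so
$w(D)$ converges for almost every $D$. Take such a disc with $\chi(D)>0$, and
normalize it to be the unit disc. Then $F_D(X,k\varpi)$ is the sum of
\[
-\sum_{i\ne j}\log|x_i-x_j|-\sum_{i,j}\log|1-x_i\bar x_j|
\]
and of terms involving $\varpi$. The displayed function is continuous from $\bar D^k$
to $(-\infty,\infty]$, and is infinite on the boundary. The other terms converge
uniformly on $\bar D^k$, by \eqref{pi} and the inequality $|1-x\bar y|\ge|x-y|$.

If $\beta<\infty$, the infimum in $G_k(D)$ equals
$-\tau\log\int e^{-F_D/\tau}d\omega^{\otimes k}/k!$. If $\beta=\infty$, it equals
$\min(F_D+2\int\xi\,d\nu)$. In both cases it converges in $(-\infty,\infty]$, by our
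choice of topology. So $G(D)$ converges, because the last term in \eqref{GD} excludes
the values of $k$ that are close to $\la(D)$. By dominated convergence $g$ is
continuous. This proves \eqref{local}, after renaming $\ep$. \qed

\section{Consequences: proofs of Theorems \ref{th2}, \ref{th3} and \ref{th4}}\label{s6}

\begin{proof}[Proof of Theorem \ref{th2}]
In case (a), let $f=\phi_i^{-1}$ and $\psi=-\log p_i$ near $\phi_i(\Sigma)$. In case
(b), let $\psi=\log d$; here $\mu$ is $f$-invariant and has Jacobian $d$ by Brolin's
theorem \cite{Br}. Write $\psi_j=\sum_{i<j}\psi\circ f^i$.

There is $\delta_0>0$ such that, for $x\in\Sigma$ and $j\ge0$, $f^j$ maps a
neighborhood of $x$ conformally onto $B(f^jx,\delta_0)$, with bounded distortion. It
multiplies $\mu$ there by $e^{\psi_j(x)}$, and it preserves $\zeta$, which takes only
the values $0$ and $\infty$ near $\Sigma$. Consequently
$\mu(B(x,t))\asymp e^{-\psi_j(x)}$ when $t\asymp|(f^j)'(x)|^{-1}$. This gives
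\eqref{U} and the doubling property, so the environments form a relatively compact
set. Condition \eqref{T} is trivial in case (a). In case (b), every point of $\Sigma$
is on the boundary of the attracting basin. By compactness the basin fills a fixed
proportion of each $B(y,\delta_0)$ with $y\in\Sigma$, and pulling back gives
\eqref{T}.

For large real $n$, define the continuous function
\[
\Theta(n)=\int g_\ep\,d\Q_n+(1-2\tau)\int\Big(\log r_n+\frac{\log n}\dm\Big)d\mu .
\]
Fix a large $L$. Let $j=j(x)$ be the first index for which
$n':=ne^{-\psi_j(x)}\le L$. By Koebe's distortion theorem, the environment of $n\mu$
at $x$ and that of $n'\mu$ at $f^jx$ differ by an isometry and by a change of
variables that tends to the identity, locally uniformly, as $L\to\infty$. Also
$r_n(x)|(f^j)'(x)|/r_{n'}(f^jx)\to1$. Both limits are uniform in $x$ and in $n\ge L$.

When $x$ has law $\mu$, the point $f^jx$ has law $\mu$ and is independent of $n'$.
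Moreover $\E\psi_j=\dm\,\E\log|(f^j)'|$, by Wald's identity in case (a) and by
invariance in case (b). Since $g_\ep$ is uniformly continuous on compact sets,
\begin{equation}\label{renew}
\lim_{L\to\infty}\ \sup_{n\ge L}\big|\Theta(n)-\E\Theta(n')\big|=0 .
\end{equation}

Now $\log(L/n')$ is the overshoot of the random walk $\psi_j$ above the level
$\log(n/L)$. By the renewal theorem \cite[Chapter XI]{Fe}, its law converges as
$n\to\infty$ if the steps generate a dense group. Then \eqref{renew} shows that
$\Theta(n)$ converges. If the steps generate $h\mathbb Z$, the law converges along
$n=e^{u+ih}$ as $i\to\infty$, uniformly in $u\in[0,h]$. Then $\Theta(e^{u+ih})$
converges uniformly to a continuous $h$-periodic function. By \eqref{local}, the
limits obtained for different $\ep$ form a Cauchy family in the uniform norm. Their
limit is $\varphi_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
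By \eqref{FL}, for every $T>0$,
\begin{equation}\label{low}
\frac{F(X,\la)}n\ge\log T-\frac12-2\sup_x\int_0^T\la(B(x,2t))\frac{dt}t
+\frac1n\int_{t>T}q(B)^2dB .
\end{equation}

(i) Take $64$ equally spaced subintervals of $[0,1]$, of length $c\le1/200$ and
including the two ends, with equal weights. Then $1/\dm=\log(1/c)/\log64$. For
$n=64^j$, sample one point independently from $\mu$ conditioned on each interval of
generation $j$. The expected value of $F$ is minus the sum of the energies of these
conditioned measures, which is at most $n\log c^j$. So $\varphi_\infty(0)\le0$.

For $n=8\cdot64^j$, use \eqref{low} with $T=c^j$. If $t<c^i/400$, then $B(x,2t)$
meets at most one interval of generation $i+1$. So the supremum in \eqref{low} is at
most $\frac8{63}\log(1/c)+C_0$, with $C_0$ absolute. Hence
\[
\varphi_\infty(\log8)\ge\Big(\frac12-\frac{16}{63}\Big)\log\frac1c-2C_0-\frac12 .
\]
We fix $c$ so that the right side is at least $10$.

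Now let $\tau$ be small. By \eqref{Phi}, \eqref{apriori} and the Cauchy--Schwarz
inequality on $\cR$, we have $G\ge\min F+\int s\,d\la-C\tau n$. As
$\int s\,d\la=\dm^{-1}n\log n+O(n)$, this gives $\varphi_\beta(\log8)\ge9$ for small
$\tau$. For $n=64^j$, displace the sampled points as in Section \ref{s7}, Steps 1 and
2. The diameters at most double, and we get
$\varphi_\beta(0)\le\log2+C\delta^\alpha+C_\delta\tau$. This is at most $2$ if
$\delta$, and then $\tau$, are small.

(ii) Consider the Cantor set in which each interval of generation $j-1$ keeps its two
end intervals, with ratio $c_j$. We take $c_j=e^{-j}$ if $j=4^i$ with $i\ge1$, and
$c_j=1/4$ otherwise. Let $\mu$ be the natural measure. Since
$\sum2^{-j}\log(1/c_j)<\infty$, $U^\mu$ is continuous. Define $V$ as in (a).

Take $j=4^i$ and $n=2^{j+i}+2^{j-1}$. As $i\to\infty$, $\Q_n$ has the same limit as
for the self-similar measure of ratio $1/4$ along the powers of $2$. Let $T$ be the
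length of the intervals of generation $j+i$. Then $r_n\asymp T$ on $\Sigma$, and the
supremum in \eqref{low} is bounded. Each interval of generation $j$ has $\la$-mass
$2^i+1/2$. The discs that contain it and meet no other such interval have measure at
least $j-C$, and $q(B)^2\ge1/4$ for all of them. Thus
$f_n\ge2^j(j-C)/(4n)-C$, which tends to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
Let $V=0$ on $\cK$ and $V=\infty$ elsewhere. Then $\mu$ is the hitting law of $\cK$
by Brownian motion from infinity, and $I(\mu)=0$.

We first check \eqref{U} with absolute constants. We may assume that $t<t'/8$, and
that $\cK$ meets both $B(x,t)$ and the complement of $B(x,t')$. From a circle of
radius $u$ around $x$, Brownian motion has a fixed positive probability of making a
loop around $x$ before it leaves the annulus of radii $u/2$ and $2u$. For
$2t\le u\le t'/2$ such a loop meets $\cK$. Let $p_0$ be the probability of reaching
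the circle of radius $t'/2$ no later than $\cK$. The Markov property gives
$\mu(B(x,t'))\ge p_0/C$ and $\mu(B(x,t))\le C(t/t')^\alpha p_0$.

The diameter of $\cK$ is between $2$ and $4$. So \eqref{apriori} yields, for $n\ge3$,
\[
\log\Delta_n\le n\int\phi\,d\mu+Cn,\qquad\phi=\log(10/r).
\]
The function $\phi$ is Lipschitz with compact support, and
$\int|\nabla\phi|^2\le\sigma_0(\R^2)\le Cn$.

Let $h(z)=z+O(1)$ map $\{|z|>1\}$ conformally onto the unbounded component of the
complement of $\cK$. Let $\mu'$ be the image under $h$ of the uniform law on
$\{|z|=e^{1/n}\}$. Then $\|\mu-\mu'\|^2=1/n$, and so
$|\int\phi\,d(\mu-\mu')|\le C$. On that circle Koebe's one-quarter theorem gives
$\dist(h(z),\cK)\ge|h'(z)|/(4n)$, whence $\phi(h(z))\le\log(Cn/|h'(z)|)$. Finally
$\log|h'|$ has mean zero on the circle. Therefore $\int\phi\,d\mu\le\log n+C$. The
case $n=2$ is trivial.
\end{proof}

\section{Proof of Proposition \ref{glue}}\label{s7}

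We place independent, nearly optimal configurations $X_D$ in the discs. The remaining
background $\la''=\la-\sum k_D\varpi_D$ satisfies $0\le\la''\le\la$ and has integer
mass $k$. We neutralize it with an independent configuration $Y$. We may assume that
every $G_{k_D}(D)$ is finite.

\medskip\noindent\emph{Step 1: Smearing the remaining background.} Fix
$\delta\le1/10$. If $\beta<\infty$, let $\pi_y$ be the uniform law on
$\{z\in B(y,\delta r(y)):\xi(z)\le2\kappa\}$, for $y\in\Sigma$. By \eqref{T} this set
has area at least $(\delta r(y))^2/\kappa$. If $\beta=\infty$, let $\pi_y$ be the
Dirac mass at $y$. Put $\rho''=\int\pi_y\,d\la''(y)$ and $e=\rho''-\la''$. We claim
that for every configuration of $n$ points
\begin{equation}\label{test}
\|e\|^2\le C\delta^\alpha n,\qquad|\langle q,e\rangle|\le C\delta^{\alpha/2}(\cE+n).
\end{equation}
Only $\beta<\infty$ needs proof.

For smooth $\phi$,
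\[
\Big|\int\phi\,d\pi_y-\phi(y)\Big|\le C\int_{B(y,\delta r(y))}
\frac{|\nabla\phi(z)|}{|z-y|}\,dz .
\]
By duality, $\|e\|^2\le C\int v^2$, where
$v(z)=\int\1\{|z-y|<\delta r(y)\}\,|z-y|^{-1}d\la(y)$. By \eqref{frost},
\[
\int v^2\le C\iint_{|y-y'|<3\delta r(y)}\log\frac{6\delta r(y)}{|y-y'|}\,
d\la(y)\,d\la(y')\le C\delta^\alpha n .
\]

In $\langle q,e\rangle=\int q(B)e(B)\,dB$, the discs that are not small thus
contribute at most $\cE^{1/2}\|e\|$. For the small ones it suffices to show that
$\int_\cS\1_B(x)|e(B)|\,dB\le C\delta^{\alpha/2}$ for every $x$. By \eqref{frost}, the
density of $\rho''$ is at most $C\delta^{\alpha-2}r^{-2}$, and
$(\rho''+\la'')(B(x,t))\le C(t/r(x))^\alpha$ for $t\le r(x)/4$. This takes care of the
radii $t\le\sqrt\delta\,r(x)$. For larger small discs, only the points
$y\in B(x,r(x))$ matter, and they have mass at most $2$. Each is displaced by at most
$2\delta r(x)$. Such a displacement crosses $\partial B$ for a proportion at most
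$C\delta r(x)/t$ of the discs of radius $t$ that contain $x$. Integrating against
$dt/t$ gives $C\sqrt\delta$, and \eqref{test} follows.

\medskip\noindent\emph{Step 2: Sampling.} Subdivide $[-2,2)^2$ dyadically, down to a
generation in which all squares have $\la$-mass less than $1$. Then move up the tree.
In each square, collect the unused parts of $\la''$ from the four children, and form
as many pieces of mass $1$ as possible. At most three are formed per square. This
writes $\la''=\sum_{i=1}^k\la_i$, where $\la_i$ is a probability measure on a square
$\square_i$ of side $\ell_i$. Let $Y$ consist of independent points with laws
$\rho_i=\int\pi_y\,d\la_i(y)$.

Since $\la(\square_i)\ge1$, we have $r\le C\ell_i$ on $\square_i$. So the support of
$\rho_i$ has diameter at most $C\ell_i$, and
\[
\E F(Y,\la'')=\|e\|^2-\sum_i\|\rho_i\|^2\le\|e\|^2+\int\log r\,d\la''
+\sum_i\int\log\frac{C\ell_i}r\,d\la_i .
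\]
Suppose that $\ell_i/r(y)>e^u\ge2$ for some $y\in\square_i\cap\Sigma$. By \eqref{U},
the concentric square of side $3\ell_i$ has $\la$-mass at least $e^{\alpha u}/C$. By
Lemma \ref{vol} there are at most $Cne^{-\alpha u}$ such dyadic squares. So the last
sum is at most
\[
Ck+\int_0^\infty\min(k,Cne^{-\alpha u})\,du\le\ep n+C_\ep k .
\]

If $\beta=\infty$, then $\sS(Y)=0$, because $\xi=0$ $\la$-a.e. If $\beta<\infty$, the
density of $Y$ is the permanent of the matrix $(\frac{d\rho_i}{d\omega}(y_j))$. It is
at most $\prod_j\frac{d\rho''}{d\omega}(y_j)$. Since $\xi\le2\kappa$ holds
$\rho''$-a.e., the density bound of Step 1 gives
\[
H(Y)\le-2\int\log r\,d\la''+C_\delta k .
\]

\medskip\noindent\emph{Step 3: Conclusion.} Let $P$ be the law of $X'\cup Y$, where
$X'=\bigcup X_D$. Let $q'$ be the counting measure of $X'$ minus
$\la-\la''$. Averaging over $Y$, the terms that involve $e$ in $F(X'\cup Y,\la)$ are
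\[
2\langle q',e\rangle+\|e\|^2\le2\langle q'+e,e\rangle=2\,\E_Y\langle q,e\rangle .
\]
We bound this by \eqref{test}, and we bound $F(X',\la-\la'')$ by Lemma \ref{neu}. By
\eqref{entsplit}, $H(P)\le\sum H(X_D)+H(Y)+\log\binom nk$, and
$\log\binom nk\le\ep n+C_\ep k$. The terms in $\log r$ add up to
$(2\tau-1)\int s\,d\la''+O(k)$. Hence
\[
\Phi(P)\le\sum_DG_{k_D}(D)+C\ep n+C_{\ep,\delta}\,k+C\delta^{\alpha/2}(\E\cE+n).
\]
Now $\Phi(P)$ is finite, and $\E\cE\le2\Phi(P)+Cn$ by \eqref{apriori}. For small
$\delta$ we can therefore absorb $\E\cE$ in the left side, and get
\[
(1-C\delta^{\alpha/2})\,G\le\sum_DG_{k_D}(D)+C(\ep+\delta^{\alpha/2})n+C_{\ep,\delta}\,k .
\]
The empty family, with $\ep$ and $\delta$ fixed, gives $G\le Cn$. Using this in the
general inequality, choosing $\delta^{\alpha/2}\le\ep$, and renaming $\ep$, we obtain
the proposition. \qed

\end{document}
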